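# The Colombo–van Geemen bound is sharp

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C$ be a very general complex curve of genus $g$. We prove that the $s$-th Beauville component of $C$ in its Jacobian is nonzero modulo algebraic equivalence if and only if $g\ge 2s+1$. This settles a conjecture of Colombo–van Geemen and Voisin. The best previous bound was quadratic in $s$. We also prove Polishchuk's conjecture on the tautological ring of a very general Jacobian in the whole range where it predicts no relations.

## 1. Introduction

Let $C$ be a smooth projective complex curve of genus $g\ge3$, embedded in its Jacobian $JC$. Chow groups have rational coefficients, and $A(X)$ denotes the Chow ring modulo algebraic equivalence. Beauville's decomposition [B1] gives

$$[C]=\sum_{s\ge0}C_{(s)}\in A(JC),\qquad [m]_*C_{(s)}=m^{s+2}C_{(s)}.$$

Colombo and van Geemen [CvG] proved that $C_{(s)}=0$ for $s\ge\gamma-1$ if $C$ has a map of degree $\gamma$ to $\mathbb P^1$. In particular, $C_{(s)}=0$ whenever $g\le 2s$. They asked whether this is optimal for a very general curve. Voisin states the affirmative answer as [V, Conjecture 1.4].

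**Previous results.** For very general $C$, the nonvanishing of $C_{(s)}$ was known in these cases:

- $s=1$ and $g\ge3$ (Ceresa [Ce]);
- $s=2$ and $g\ge 11$ (Fakhruddin [F]);
- $g>s(s+3)/2$ (Voisin [V, Corollary 1.7], building on Ikeda [I]).

The recent paper [L+] records Voisin's bound as the known range. It proves nonvanishing for $s=2$, $g\ge4$ modulo *rational* equivalence. The first open case of the conjecture was $s=2$, $g=5$.

**Theorem A.** *For a very general curve of genus $g\ge3$, one has $C_{(s)}\neq0$ in $A(JC)$ if and only if $g\ge2s+1$. More generally, for a very general $\gamma$-gonal curve of genus $g$, where $2\le\gamma\le (g+3)/2$, one has $C_{(s)}\ne0$ if and only if $s\le\gamma-2$.*

We deduce this from a stronger statement. Let $p_m\in A^m(JC)$ be the Fourier transform of $C_{(m-1)}$, normalised as in [P1]. These classes generate Beauville's tautological ring [B2]. A monomial $p_{m_1}\cdots p_{m_d}$ has codimension $i=\sum m_a$ and Beauville *level* $j=\sum(m_a-1)$.

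**Theorem B.** *For a very general curve of genus $g\ge 3$, the monomials $p_{m_1}\cdots p_{m_d}$ with*

$$i+j=\sum_a(2m_a-1)\le g$$

*are linearly independent in $A(JC)$.*

The bound is optimal, since the relations of [P1, Theorem 0.1] begin at $i+j=g+1$. Those relations define a ring $R_g$, and Polishchuk conjectured that $R_g\to A(JC)$ is injective for very general $C$. Moonen [M] showed that the abstract ring $R_g$ has no relations for $i+j\le g$. Theorem B shows that the cycles themselves have none.

**Corollary C.** *Let $C$ be very general of genus $g\ge3$.*

1. *For $s\ge1$, the $s$-th Pontryagin power of the Ceresa cycle $[C]-[-1]_*[C]$ is nonzero in $A(JC)$ if and only if $g\ge2s+1$.*
2. *Polishchuk's conjecture holds in every level $j\le(g+1)/3$. It holds in full for $g\le7$.*

We do not prove Polishchuk's conjecture in full for $g\ge8$.

**Method.** Our setting resembles that of [P2]. There Polishchuk treats all the relative symmetric powers of a family of curves as one module over the correspondences that add or remove a multiple point, and transfers information between this module and the Jacobian. He shows that the module is free over two operators that add a simple point [P2, Corollary 3.11].

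Our diagonal operators $\delta_J$ are ordered versions of his operators $P_{m,0}(\mathcal C)$, which add a moving point of multiplicity $m$. Over a versal base, and in a range of degrees, we show that these operators generate the Hodge classes and satisfy only the relations of a free module (§4). This forces certain diagonals to be independent modulo algebraic equivalence (§5). Polishchuk's pull-back formula then transfers the result to the Jacobian (§6).

The new ingredient is a connectivity theorem, in the style of Nori [N], for configuration spaces of the general curve (§3). Its proof uses K. Saito's logarithmic forms [S]. It also computes cohomology on a product of curves in two ways, as in work on syzygies such as [EL].

## 2. Notation

A *good base* is a smooth connected affine variety $B$ with an étale map to the stack $\mathcal M_{g,1}$, subject to two conditions. Write $\mathcal C\to B$ for the family, $e$ for its section and $K$ for the relative canonical bundle. We require that $e^*K$ be trivial, and that for every fibre $C$ and every $k$,

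$$\operatorname{codim}_{C^k}\{(y_1,\dots,y_k): h^0(y_1+\dots+y_k)\ge2\}\ \ge\ g-k+1.\tag{1}$$

Condition (1) holds for a general curve by the Brill–Noether theorem [ACGH, Ch. V]. Hence every variety that is dominant and generically finite over $\mathcal M_{g,1}$ has a dense open subset that is a good base.

In §§2–5, $B$ is a good base and products of $B$-schemes are taken over $B$. For a finite set $I$, let $X_I=\mathcal C^I$, with coordinates $x_i$, and put $x_0=e$. The *boundary* of $X_I$ is the union of the divisors $x_i=x_j$ for distinct $i,j\in I\sqcup\{0\}$. Let $U_I$ be its complement.

We also fix *auxiliary curves* $D_a\to B$, for $a\in T$. These are arbitrary smooth projective families of connected curves, each with a section. Put $t=|T|$, $S_A=\prod_{a\in A}D_a$ and $S=S_T$.

Cohomology has complex coefficients. For a $B$-variety $Y$, let $\varepsilon_a$ be pull-back by the self-map of $S\times Y$ that replaces the $a$-th coordinate by the section. The $\varepsilon_a$ are commuting idempotents, and

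$$h^N(Y)=\bigcap_{a\in T}\ker\varepsilon_a\subset H^N(S\times Y)$$

is a direct summand as a mixed Hodge structure. We use the same notation for cohomology with supports.

For a mixed Hodge structure $V$, let $V^{p,p}\subset F^p\cap W_{2p}$ be the $(p,p)$ piece of Deligne's bigrading. The functor $V\mapsto V^{p,p}$ is exact and compatible with cup products. By a *Hodge class of codimension $c$* we mean an element of $(H^{2c})^{c,c}$. Cycle classes are Hodge classes.

A *cube* of complexes is a covariant functor $Q$ on the subsets of a finite set $\Lambda$. Its iterated cone is $\operatorname{Tot}Q=\bigoplus_{J\subset \Lambda}Q(J)[|\Lambda\setminus J|]$.

To obtain strictly commuting cubes, fix finite affine covers of $\mathcal C$ and of each $D_a$. We compute $R\Gamma$ on products by the total Čech complex with one Čech direction for each factor. This model is exact on quasi-coherent sheaves and functorial for pull-back along projections.

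## 3. A connectivity theorem

**Theorem 3.1.** *If $N\le g+t$ and $N-p<|I|$, then every class in $F^ph^N(U_I)$ is a sum of pull-backs of classes in the groups $h^N(U_{I\setminus i})$, $i\in I$.*

The proof needs four lemmas. Put $n=|I|$.

### 3.1. Pull-backs split

The following is a fibrewise form of the splitting in [CEF] for configuration spaces of manifolds with boundary.

**Lemma 3.2.** *There is a vector space decomposition $H^N(S\times U_I)=\bigoplus_{A\subset T,\,J\subset I}V_{A,J}$ such that pull-back from $S_A\times U_J$ is injective, with image $\bigoplus_{A'\subset A,\,J'\subset J}V_{A',J'}$.*

*Proof.* Since $e^*K$ is trivial, $e$ has a fibrewise tubular neighbourhood $B\times\{|z|<3\}$. Let $\varphi$ be a fibrewise self-embedding of $\mathcal C\setminus e$ that maps $\{0<|z|\le2\}$ radially onto $\{1<|z|\le2\}$ and is the identity elsewhere. It is isotopic to the identity through embeddings over $B$.

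Choose distinct constants $w_i$, $i\in I$, with $0<|w_i|<1$. For $J\subset I$, define $\psi_J:U_I\to U_I$ by

$$\psi_J(x)_i=\varphi(x_i)\quad(i\in J),\qquad \psi_J(x)_i=w_i\quad(i\notin J).$$

Then $\psi_J=s_J\circ\mathrm{pr}_J$, where $s_J:U_J\to U_I$ satisfies $\mathrm{pr}_J\circ s_J\simeq \mathrm{id}$ over $B$. So $\mathrm{pr}_J^*$ is injective and has the same image as $\psi_J^*$.

We have $\psi_J\psi_{J'}\simeq\psi_{J\cap J'}$ over $B$. Indeed, the coordinates of the composite outside $J\cap J'$ are distinct constants in the punctured disc missed by $\varphi^2$. Move them to the $w_i$ inside that punctured disc, keeping them distinct. Then deform $\varphi^2$ to $\varphi$ inside the image of $\varphi$.

Thus the $\psi_{I\setminus i}^*$ and the $\varepsilon_a$ are commuting idempotents on $H^N(S\times U_I)$. Take their simultaneous eigenspaces. ∎

The lemma has two consequences.

**(S1)** The total complex of the cube $(A,J)\mapsto H^N(S_A\times U_J)$ has cohomology only at the last vertex $(T,I)$.

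**(S2)** If $\alpha_i\in h^N(U_{I\setminus i})$ and $\sum_i\mathrm{pr}^*\alpha_i=0$, then $\alpha_i=\sum_{j\ne i}\mathrm{pr}^*\eta_{ij}$ for some $\eta_{ij}=-\eta_{ji}\in h^N(U_{I\setminus\{i,j\}})$.

Both hold because each summand $V_{A,J}$ with $(A,J)\neq(T,I)$ contributes the augmented chain complex of a simplex, which is exact. Pull-backs are morphisms of mixed Hodge structures. Hence, in (S2) and in Theorem 3.1, the classes produced can be chosen of type $(p,p)$ when the given classes have that type.

### 3.2. Logarithmic forms

Let $\Theta_I\subset T_{X_I}$ be the sheaf of vector fields on the total space $X_I$ that are tangent to every boundary component. Let $f:\mathcal C\times X_I\to X_I$ be the projection, and put

$$\mathcal V_I=f_*K^{2}\Big(e+\sum_{i\in I}x_i\Big).$$

The higher direct images vanish, and $\mathcal V_I$ is a vector bundle.

**Lemma 3.3.** *There is an isomorphism $\Theta_I\cong\mathcal V_I^\vee$. For $J\subset I$, pull-back of forms corresponds to the natural inclusion $\mathrm{pr}^*\mathcal V_J\subset\mathcal V_I$.*

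*Proof.* The variety $X_I$ is étale over the $(n+1)$-fold fibre power of $\mathcal M_{g,1}$ over $\mathcal M_g$. By deformation theory, the cotangent bundle of $\mathcal M_g$ pulls back to $f_*K^2$, and that of the $j$-th copy of $\mathcal M_{g,1}$ pulls back to $f_*K^2(x_j)$. So $\Omega^1_{X_I}$ is the sum of the $f_*K^2(x_j)$, for $j\in I\sqcup\{0\}$, amalgamated along $f_*K^2$. This gives a map

$$\kappa:\Omega^1_{X_I}\to\mathcal V_I$$

compatible with projections. Modulo $f_*K^2$ it is the natural map on polar parts, so it is an isomorphism over $U_I$.

Now work near a general point of $x_i=x_j$. Let $z$ be a local fibre coordinate on the universal curve over $\mathcal M_g$, and put $z_i=z(x_i)$. The polar parts at these two points have bases

$$\frac{dz^2}{z-z_i},\ \frac{dz^2}{z-z_j}\quad\text{in the source},\qquad \frac{dz^2}{z-z_i},\ \frac{dz^2}{(z-z_i)(z-z_j)}\quad\text{in the target}.$$

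Hence $\det\kappa$ is a unit times $z_i-z_j$.

The value of $\kappa(dz_i)$ at a point is the quadratic differential representing the covector $dz$ at $(C,x_i)\in\mathcal M_{g,1}$. Therefore $\kappa(dz_i-dz_j)$ vanishes along $x_i=x_j$. It follows that $\kappa$ extends to an isomorphism $\Omega^1(\log\{x_i=x_j\})\to\mathcal V_I$ near our point.

So $\kappa^\vee$ embeds $\mathcal V_I^\vee$ in $T_{X_I}$, and its image agrees with $\Theta_I$ outside codimension two. Tangency to a component can be tested at its generic point, so $\mathcal V_I^\vee\subset\Theta_I$. Sections of a vector bundle extend across codimension two, so equality holds. ∎

It follows that the vector fields on $S\times X_I$ tangent to the boundary form a locally free sheaf. Its dual $\mathcal A^1$ sits in an exact sequence

$$0\to\mathcal V_I\to\mathcal A^1\to\Omega^1_{S/B}\to0,\tag{2}$$

where pull-backs are understood. Put $\mathcal A^m=\bigwedge^m\mathcal A^1$. Tangent vector fields are closed under brackets, so by Cartan's formula $\mathcal A^\bullet$ is a subcomplex of the direct image of the algebraic de Rham complex of $S\times U_I$.

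**Lemma 3.4.** *The image of $\mathbb H^N(S\times X_I,\mathcal A^{\ge p})\to H^N(S\times U_I)$ contains $F^p$.*

*Proof.* Locally, the boundary is a hyperplane arrangement. Blow up the strict transforms of its closed strata in order of increasing dimension. This gives $\beta:\widetilde X\to S\times X_I$, with $\widetilde X$ smooth and with normal crossing boundary $\partial$ (see [DP]).

The local flow of a vector field tangent to the boundary preserves each stratum. It therefore lifts to $\widetilde X$ and preserves $\partial$. So such vector fields lift to logarithmic vector fields. Dually,

$$\Omega^m_{\widetilde X}(\log\partial)\subset\beta^*\mathcal A^m$$

as sheaves of rational forms. The lifted vector fields are regular, so Cartan's formula shows that $\beta^*\mathcal A^\bullet$ is also a complex. Since $R\beta_*\mathcal O=\mathcal O$, the projection formula gives

$$\mathbb H^N(\widetilde X,\beta^*\mathcal A^{\ge p})=\mathbb H^N(S\times X_I,\mathcal A^{\ge p}).$$

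Finally, compute $F^p$ on a normal crossing compactification of $(\widetilde X,\partial)$, as in [De]. Restriction to $\widetilde X$ shows that every class in $F^p$ comes from $\mathbb H^N(\widetilde X,\Omega^{\ge p}_{\widetilde X}(\log\partial))$. ∎

### 3.3. The vanishing

Let $Q_k$ be the total complex of the cube $J\mapsto R\Gamma(X_J,\bigwedge^k\mathcal V_J)$, for $J\subset I$.

**Lemma 3.5.** *$H^q(Q_k)=0$ for $q\le\min(n-1,\ g-k)$.*

*Proof.* The exterior power is a functorial direct summand of the tensor power, so we may replace $\bigwedge^k\mathcal V_J$ by $\mathcal V_J^{\otimes k}$.

Let $y_1,\dots,y_k$ be the coordinates on $\mathcal C^k$, and let $\mathcal L=K^2(e)^{\boxtimes k}$. On $\mathcal C^k\times X_J$ put

$$\mathcal L_J=\mathcal L\Big(\sum_{l=1}^k\sum_{j\in J}\{y_l=x_j\}\Big).$$

By the Künneth formula, the derived direct image of $\mathcal L_J$ on $X_J$ is $\mathcal V_J^{\otimes k}$. This is natural in $J$, so our cube is quasi-isomorphic to $J\mapsto R\Gamma(\mathcal C^k\times X_J,\mathcal L_J)$.

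We now project to $\mathcal C^k$ instead. By the Čech spectral sequence, it suffices to prove the vanishing with $\mathcal C^k$ replaced by any affine open subset $Y=\operatorname{Spec}R$.

Let $Z=y_1+\dots+y_k$ be the universal divisor on $Y\times\mathcal C$. Let $E$ be the Čech complex of $\mathcal O(Z)$, which is a bounded complex of flat $R$-modules. Over $Y$, the cube is $J\mapsto\mathcal L(Y)\otimes_R E^{\otimes J}$. Its maps insert the canonical section $R\to E$. Its total complex is therefore

$$\mathcal L(Y)\otimes_R\overline E^{\otimes n},\qquad \overline E=\operatorname{Cone}(R\to E).$$

By the sequence $0\to\mathcal O\to\mathcal O(Z)\to\mathcal O_Z(Z)\to0$, the complex $\overline E$ is quasi-isomorphic to

$$H^0(\mathcal O_Z(Z))\longrightarrow H^1(Y\times\mathcal C,\mathcal O).$$

These are finite projective $R$-modules, placed in degrees $0$ and $1$. At a point $y\in Y$, the kernel of the map on fibres is $H^0(\mathcal O(Z_y))/\mathbb C$. By (1), the map is the inclusion of a subbundle outside a closed set $\Sigma$ of codimension at least $g-k+1$.

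Thus $\overline E^{\otimes n}$ is represented by a complex $G$ of vector bundles in degrees $0,\dots,n$. On $Y\setminus\Sigma$, its only cohomology sheaf is in degree $n$. Consider the exact sequence

$$\mathbb H^q_\Sigma(Y,G)\to\mathbb H^q(Y,G)\to\mathbb H^q(Y\setminus\Sigma,G).$$

The right term vanishes for $q\le n-1$. The left term vanishes for $q\le g-k$, because local cohomology of a vector bundle on a smooth variety vanishes below the codimension of the support. ∎

*Proof of Theorem 3.1.* By Lemma 3.3, the complexes $R\Gamma(S_A\times X_J,\mathcal A^{\ge p})$ form a cube in $(A,J)$. We claim that its total complex has no cohomology in degree $N$.

Filter first by the degree of forms and then by (2). The graded pieces split into summands indexed by an integer $k$ and a subset $T_1\subset T$ of size $b$, with $k+b\ge p$. By the Künneth formula, the total complex of such a summand is

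$$\Big(Q_k\otimes\bigotimes_{a\in T_1}R\Gamma(D_a,\Omega^1_{D_a/B})\otimes\bigotimes_{a\notin T_1}\operatorname{Cone}\big(\mathcal O(B)\to R\Gamma(D_a,\mathcal O)\big)\Big)[-k-b],$$

with tensor products over $\mathcal O(B)$. The factors indexed by $a$ have projective cohomology. It lies in degrees $\ge0$ for $a\in T_1$, and in degree $1$ for $a\notin T_1$.

Hence only groups $H^q(Q_k)$ with $q\le N-k-b-(t-b)$ can contribute to degree $N$. For such $q$,

$$q\le N-k-b\le N-p\le n-1,\qquad q\le N-k-t\le g-k.$$

These groups vanish by Lemma 3.5, which proves the claim.

Let $\alpha\in F^ph^N(U_I)$. By Lemma 3.4 and the claim, $\alpha$ maps to zero in $H^N$ of the total complex of the de Rham cube of the varieties $S_A\times U_J$. By (S1), the spectral sequence of this cube is concentrated in one column at $E_2$. So that group $H^N$ is the quotient of $H^N(S\times U_I)$ by the pull-backs from the other vertices. Thus $\alpha$ is a sum of such pull-backs. Applying $\prod_a(1-\varepsilon_a)$ finishes the proof. ∎

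## 4. Generators and relations for the diagonal operators

Put $M^c(I)=h^{2c}(X_I)^{c,c}$. For nonempty $J\subset I$, let $\Delta_J$ be the class of the locus where all the $x_j$, $j\in J$, coincide. If $|J|=1$, then $\Delta_J=1$. Define

$$\delta_J:M^{c-|J|+1}(I\setminus J)\to M^c(I),\qquad \delta_J\zeta=\Delta_J\cdot\mathrm{pr}^*\zeta .$$

This is the ordered version of Polishchuk's operator $P_{|J|,0}(\mathcal C)$. We omit codimensions when homogeneity determines them.

**Proposition 4.1.**

*(a) If $c<|I|$ and $2c\le g+t$, then $M^c(I)=\sum_J\delta_JM(I\setminus J)$.*

*(b) Suppose that $c\le|I|$ and $2c\le g+t+1$. If $\sum_J\delta_J\zeta_J=0$ in $M^c(I)$, then for every $J$,*

$$\zeta_J\in\sum_{\emptyset\neq J'\subset I\setminus J}\delta_{J'}M\big(I\setminus(J\cup J')\big).$$

*Proof.* A *pattern* on $I$ is a set $P$ of disjoint nonempty subsets of $I$, called blocks. The blocks need not cover $I$. Let $X(P)\subset X_I$ be the locus where the coordinates in each block coincide and all remaining coordinates equal $e$.

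Regarding $P$ as an index set, we have $X(P)\cong X_P$. The open subsets $U_P\subset X(P)$ stratify $X_I$. Let $Y_r(I)$ be the closed union of the strata with $|P|\le r$, and put

$$L_r(I)=h^{2c}_{Y_r(I)}(X_I)^{c,c}.$$

Set $c'=c-|I|+r$. The localisation sequence and the Thom isomorphism give an exact sequence

$$\bigoplus_{|P|=r}h^{2c'-1}(U_P)^{c',c'}\xrightarrow{\ \partial\ }L_{r-1}(I)\to L_r(I)\xrightarrow{\ \mathrm{res}\ }\bigoplus_{|P|=r}h^{2c'}(U_P)^{c',c'}\to0.\tag{3}$$

To see that res is onto, note that a class in its target has lowest possible weight. It therefore extends to the smooth variety $S\times X(P)$ by [De, Corollaire 3.2.17]. Apply the Gysin map and the projector onto $h$.

Identify cohomology with supports with Borel–Moore homology. Then $\delta_J$ is smooth pull-back along $\mathcal C\times Y_{r-1}(I\setminus J)\to Y_{r-1}(I\setminus J)$, followed by push-forward along the closed embedding into $Y_r(I)$. It therefore maps the sequence (3) for $(I\setminus J,\,r-1,\,c-|J|+1)$ to the sequence for $(I,r,c)$. On the outer terms it is pull-back along $U_P\to U_{P\setminus\{J\}}$, for the patterns $P$ having $J$ as a block. For disjoint $J,J'$, we have $\delta_J\delta_{J'}=\delta_{J'}\delta_J$.

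*(a)* Let $\alpha\in L_r(I)$, with $r\le|I|$. We have $c'<r$ and $2c'\le g+t$. By Theorem 3.1, each component of $\operatorname{res}\alpha$ is a sum of pull-backs from the $U_{P\setminus\{J\}}$. By surjectivity of res, there are classes $\zeta_J\in L_{r-1}(I\setminus J)$ with $\operatorname{res}(\alpha-\sum\delta_J\zeta_J)=0$. The difference comes from $L_{r-1}(I)$. Since $L_{|I|}(I)=M^c(I)$ and $L_{-1}(I)=0$, descending induction proves (a).

*(b)* Say that a relation $(\zeta_J)$ has *height at most $r$* if the $\zeta_J$ have lifts $\tilde\zeta_J\in L_{r-1}(I\setminus J)$ with $\sum\delta_J\tilde\zeta_J=0$ in $L_r(I)$. Every relation has height at most $|I|$, and a relation of height at most $0$ is zero. It suffices to lower the height by one while changing each $\zeta_J$ only by an element of $\sum_{J'}\operatorname{im}\delta_{J'}$.

*Step 1.* Restrict the relation to $U_P$, where $|P|=r$. This gives

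$$\sum_{J\in P}\mathrm{pr}^*\big(\tilde\zeta_J|_{U_{P\setminus\{J\}}}\big)=0 .$$

Apply (S2) for every $P$, and lift the resulting classes through res. We obtain classes $\eta_{J,J'}=-\eta_{J',J}\in L_{r-2}(I\setminus(J\cup J'))$, for disjoint $J,J'$, such that

$$\operatorname{res}\Big(\tilde\zeta_J-\sum_{J'}\delta_{J'}\eta_{J,J'}\Big)=0 .$$

Replace $\tilde\zeta_J$ by this difference. By antisymmetry, the relation still holds in $L_r(I)$. Each $\tilde\zeta_J$ now lifts to some $\zeta'_J\in L_{r-2}(I\setminus J)$.

*Step 2.* The class $\sum\delta_J\zeta'_J\in L_{r-1}(I)$ maps to zero in $L_r(I)$. So it equals $\partial\omega$ for some $\omega$ in the first term of (3). Since $2c'-1\le g+t$ and $c'-1<r$, Theorem 3.1 gives $\omega=\sum\delta_J\omega_J$. Then

$$\sum_J\delta_J(\zeta'_J-\partial\omega_J)=0\quad\text{in }L_{r-1}(I).$$

The classes $\partial\omega_J$ map to zero in $M(I\setminus J)$. Hence the relation obtained in Step 1 has height at most $r-1$. ∎

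## 5. Diagonals modulo algebraic equivalence

For a single pointed curve $(C,e)$, we also write $X(P)\subset C^n$ for the subvariety defined by a pattern $P$ on $\{1,\dots,n\}$.

**Theorem 5.1.** *Let $C$ be very general, and suppose that $2n-3d\le g$. Let $Z=\sum_Qa_Q[X(Q)]$ be a rational linear combination over the patterns with $d$ blocks. If $Z=0$ in $A(C^n)$, then $a_P=0$ for every partition $P$ of $\{1,\dots,n\}$ into $d$ blocks of size at least two.*

To reach this range we will treat some of the factors of $X_I$ as auxiliary curves.

For $i\in I$, let $\varepsilon_i$ be pull-back by the map that replaces $x_i$ by $e$. Put $\rho=\prod_{i\in I}(1-\varepsilon_i)$. Call a class *reduced* if it is killed by the idempotents of all its coordinates, including any auxiliary ones. We omit pull-backs from the notation. The projector $\rho$ respects products of classes that involve disjoint sets of coordinates.

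Let $e_i$ be the class of $x_i=e$. Since $e^*K$ is trivial, $\varepsilon_ie_i=0$. Define $\overline\Delta_J=\rho\Delta_J$ on $X_J$. It is zero if $|J|=1$, and

$$\overline\Delta_J=\Delta_J-\sum_{i\in J}\ \prod_{j\in J\setminus i}e_j\qquad(|J|\ge2).\tag{4}$$

For a pattern $Q$ whose blocks all have size at least two, put $\overline\Delta_Q=\prod_{J\in Q}\overline\Delta_J$. A *term of shape $Q$* is a class $\overline\Delta_Q\cdot\zeta$, where $\zeta$ is a reduced Hodge class in the remaining coordinates.

**Lemma 5.2.** *Let $D\to B$ be an auxiliary curve. Let $d\ge0$ and $c=|I|-d$, and suppose that $2c-d\le g$. Then every reduced Hodge class $\alpha$ of codimension $c$ on $D\times X_I$ is a sum of terms whose shapes have $d$ blocks and do not cover $I$.*

*Proof.* We first obtain shapes with $d$ blocks, by induction on $d$. There is nothing to prove if $d=0$ or $c<0$.

Otherwise choose $T'\subset I$ with $|T'|=d-1$, and take $S=D\times X_{T'}$, so that $t=d$. Then $\alpha\in M^c(I\setminus T')$, with $|I\setminus T'|=c+1$ and $2c\le g+t$. Apply Proposition 4.1(a) and then $\rho$. This gives

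$$\alpha=\sum_{|J|\ge2}\overline\Delta_J\,\zeta_J,$$

where $\zeta_J$ is a reduced Hodge class on $D\times X_{I\setminus J}$. Its codimension is $c_J=|I\setminus J|-(d-1)\le c-1$. Since $2c_J-(d-1)\le g$, induction applies to $\zeta_J$.

If a shape with $d$ blocks covers $I$, its coefficient is a reduced class in $H^0(D)$. Such a class is zero, because $D$ is connected. ∎

**Lemma 5.3.** *Let $P$ be a partition of $I$ into $d$ blocks of size at least two. Put $c=|I|-d$, and suppose that $2c-d\le g$. Let $\Lambda\subset I$ contain exactly one element of each block of $P$. Then $\overline\Delta_P\in H^{2c}(X_I)$ is not a sum of classes of the following two kinds:*

*(i) terms whose shape $Q$ has $d$ blocks, with $Q\ne P$;*

*(ii) terms of shape $\{J\}$, with $J\cap\Lambda=\emptyset$.*

*Proof.* We use induction on $d$. If $d=0$, then $I=\emptyset$ and $\overline\Delta_P=1$, and there are no terms of either kind.

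Let $d\geq1$, and suppose that $\overline\Delta_P$ plus a sum of such terms is zero. Fix a block $J_1\in P$ and put $\Lambda'=\Lambda\setminus J_1$, so that $|\Lambda'|=d-1$. We assign each summand to one of its blocks that is disjoint from $\Lambda'$:

- Assign $\overline\Delta_P$ to $J_1$.
- A term of kind (i) has $d$ disjoint blocks, so at least one misses $\Lambda'$. Assign it to any such block.
- Assign a term of kind (ii) to its block $J$. Here $J\ne J_1$, because $J_1$ meets $\Lambda$.

Collecting terms gives

$$\sum_{J\subset I\setminus\Lambda',\ |J|\ge2}\overline\Delta_J\,\zeta_J=0,$$

with each $\zeta_J$ reduced. Put $P'=P\setminus\{J_1\}$. By construction, $\zeta_{J_1}$ is $\overline\Delta_{P'}$ plus terms of kind (i) for the partition $P'$ of $I\setminus J_1$.

Take $S=X_{\Lambda'}$, so that $t=d-1$. By (4), the relation can be rewritten as $\sum_J\delta_J\zeta_J=0$ in $M^c(I\setminus\Lambda')$. This adds terms with $|J|=1$ and leaves the $\zeta_J$ with $|J|\ge2$ unchanged.

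We have $|I\setminus\Lambda'|=c+1$ and $2c\le g+t+1$. Apply Proposition 4.1(b) and then $\rho$. We find

$$\zeta_{J_1}=\sum_{J'\subset I\setminus(J_1\cup\Lambda')}\overline\Delta_{J'}\,\eta_{J'},$$

where the $\eta_{J'}$ are reduced Hodge classes. The right side consists of terms of kind (ii) for $(P',\Lambda')$. Since $2(c-|J_1|+1)-(d-1)\le g$, this contradicts the induction hypothesis. ∎

*Proof of Theorem 5.1.* There are countably many combinations $Z$, and the class of each in $A(C^n)$ is independent of $e$. The locus of curves on which a given $Z$ is algebraically trivial is a countable union of closed subsets. By the usual Hilbert scheme argument, it therefore suffices to treat a combination $Z$ that is algebraically trivial on the geometric generic fibre over $\mathcal M_{g,1}$.

Such an algebraic equivalence can be parametrised by a single smooth connected projective curve. It is defined over a finite extension of the function field. Put $I=\{1,\dots,n\}$ and $c=n-d$. After spreading out and shrinking, we obtain a good base $B$, an auxiliary curve $D\to B$ with sections $o$ and $u$, and a cycle $W\in \mathrm{CH}^c(D\times X_I)$ such that

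$$Z=u^*W-o^*W\quad\text{in }\mathrm{CH}^c(X_I).$$

Use $o$ to define $\varepsilon_D$, and put $\alpha=\rho(1-\varepsilon_D)[W]$. This is a reduced Hodge class, and $u^*\alpha=\rho[Z]$. Since $2c-d=2n-3d\le g$, Lemma 5.2 applies to $\alpha$. Pulling back by $u$, we see that $\rho[Z]$ is a sum of terms whose shapes have $d$ blocks and do not cover $I$. None of these shapes is $P$.

On the other hand, $\rho[X(Q)]=0$ if $Q$ has a block of size one. Otherwise

$$\rho[X(Q)]=\overline\Delta_Q\prod_{i\notin\bigcup Q}e_i,$$

which is a term of shape $Q$. Hence $a_P\overline\Delta_P$ is a sum of terms of kind (i). Lemma 5.3 forces $a_P=0$. ∎

## 6. Passage to the Jacobian

*Proof of Theorem B.* Let $\mathcal P$ be the normalised Poincaré bundle on $C\times JC$. As in [P2], put $\tau_k=\mathrm{pr}_{JC*}(c_1(\mathcal P)^k)$. By the definition of the Fourier transform, $p_{k-1}=\pm\tau_k/k!$ for $k\ge2$.

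Beauville's decomposition descends to $A(JC)$, so it suffices to treat monomials of one codimension $i$ and one level $j$. These are the products $\tau_{k_1}\cdots\tau_{k_d}$ with all $k_a\ge2$ and with $d$ and $n=\sum k_a$ fixed. Here $i=n-d$ and $j=n-2d$. The hypothesis is therefore $2n-3d\le g$.

Let $\sigma:C^n\to JC$ be the Abel–Jacobi map based at $e$. On $C\times C^n$, with first coordinate $y$, formula (2.1) of [P2] reads

$$(\mathrm{id}\times\sigma)^*c_1(\mathcal P)=\sum_{l=1}^n\mu_l,\qquad \mu_l=[y=x_l]-[x_l=e]-[y=e].$$

The class $[y=e]$ has square zero and annihilates $[y=x_l]-[x_l=e]$. So for $|J|\ge2$, pushing forward to $C^n$ gives

$$\Gamma_J:=\mathrm{pr}_*\prod_{l\in J}\mu_l=\sum_{\emptyset\ne J'\subset J}(-1)^{|J\setminus J'|}\,\Delta_{J'}\prod_{l\in J\setminus J'}e_l .$$

This is the modified diagonal of Gross and Schoen [GS] in the coordinates $J$.

Now expand

$$\sigma^*(\tau_{k_1}\cdots\tau_{k_d})=\prod_{a=1}^d\mathrm{pr}_*\Big(\sum_l\mu_l\Big)^{k_a}$$

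and apply $\rho$, which also acts on $A(C^n)$. A term in which some index $l$ is missing is killed by $1-\varepsilon_l$. In every other term each index occurs exactly once. Such a term is fixed by $\rho$, because $\varepsilon_l\mu_l=0$. Hence

$$\rho\,\sigma^*(\tau_{k_1}\cdots\tau_{k_d})=k_1!\cdots k_d!\sum_{\substack{J_1\sqcup\dots\sqcup J_d=\{1,\dots,n\}\\ |J_a|=k_a}}\Gamma_{J_1}\cdots\Gamma_{J_d}.$$

The right side is a combination of classes $[X(Q)]$, where $Q$ has $d$ blocks. A partition $P$ of $\{1,\dots,n\}$ has positive coefficient if its block sizes are $k_1,\dots,k_d$, and coefficient zero otherwise. Distinct monomials have distinct multisets of block sizes. By Theorem 5.1, the monomials are linearly independent. ∎

*Proof of Theorem A.* The vanishing statements are those of [CvG]. If $g\ge2s+1$, Theorem B gives $p_{s+1}\ne0$, so $C_{(s)}\ne0$. This proves the first assertion.

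For the second we use degeneration, as in [Ce]. The case $\gamma=2$ is clear, since $C_{(0)}$ has nonzero cohomology class. The case $g=2\gamma-3$ is covered by the first assertion. So let $\gamma\ge3$, $g>2\gamma-3$ and $s\le\gamma-2$.

Take a very general curve $C_0$ of genus $2\gamma-3$, with a simply branched map of degree $\gamma$ to $\mathbb P^1$. Take a double cover $C_1\to\mathbb P^1$ of genus $g-2\gamma+3$, and glue the two curves at ramification points. Attaching rational tails at the other $\gamma-2$ points of that fibre of $C_0$ gives an admissible cover. So $C_0\cup C_1$ lies in the closure of the irreducible $\gamma$-gonal locus [HM].

Suppose that $C_{(s)}$ vanished on the whole $\gamma$-gonal locus. Algebraic triviality specialises, so the level $s$ component of $[C_0\times0]+[0\times C_1]$ would vanish in $A(JC_0\times JC_1)$. Projecting to $JC_0$ would give $(C_0)_{(s)}=0$. This contradicts the first assertion, since $2\gamma-3\ge2s+1$. Hence the vanishing locus is a countable union of proper closed subsets of the $\gamma$-gonal locus. ∎

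*Proof of Corollary C.* We use the following facts from [P1, Theorems 0.1 and 0.5, and §2]. The operator

$$\mathfrak D=-g\,\partial_1+\frac12\sum_{m,m'\ge1}\binom{m+m'}{m}\xi_{m+m'-1}\,\partial_m\partial_{m'}$$

preserves the kernel of the map $\mathbb Q[\xi_1,\xi_2,\dots]\to A(JC)$, $\xi_m\mapsto p_m$. This map factors through the finite-dimensional bigraded ring $R_g$. Multiplication by $\xi_1$ and the operator $-\mathfrak D$ generate an $\mathfrak{sl}_2$-action on $R_g$. This action preserves the level, and has weight $2i-j-g$ in codimension $i$ and level $j$.

*(1)* The Fourier transform of the $s$-th Pontryagin power is $2^s(p_2+p_4+\cdots)^s$. If $g\le2s$, every monomial in it has codimension at least $g$ and positive level, so it vanishes in $A(JC)$.

Now let $g\ge2s+1$. The level $s$ component is $2^sp_2^s$. Since $\mathfrak D^{s-1}\xi_2^s$ is a positive multiple of $\xi_{s+1}$, and $p_{s+1}\ne0$, we have $p_2^s\neq0$.

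*(2)* The level $j$ part of the kernel of $R_g\to A(JC)$ is a finite-dimensional $\mathfrak{sl}_2$-module. If it is nonzero, it contains a nonzero homogeneous element with $2i-j\le g$. When $3j\le g+1$, this gives $2(i+j)\le g+3j\le2g+1$. Hence $i+j\le g$, which contradicts Theorem B.

For $g\le7$, it remains to examine the monomials with $2i-j\le g<i+j$. These are single variables $\xi_m$ with $2m-1>g$, together with $\xi_1\xi_4$ and $\xi_2\xi_3$ when $g=7$. The single variables are zero in $R_g$, and $\xi_2\xi_3=-5\,\xi_1\xi_4$ in $R_7$ [P1, §2]. Finally, $p_1p_4\ne0$ in genus $7$, because $\mathfrak D(\xi_1\xi_4)=-2\xi_4$ and $p_4\ne0$. So the kernel has no nonzero element of nonpositive weight, and is therefore zero. ∎
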